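\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm,algorithmic}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{TraceProbe: a Fourth-Root Approximation for Norm Maximization over Polytopes Based on Trace and Frobenius Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Norm maximization asks for the largest value of $\|By-f\|_2$ over a polytope in $\R^d$ given by $n$ inequalities, where $B$ has $k\le d$ rows. It is the problem of maximizing a convex quadratic function, and is closely tied to computing the diameter of a polytope. The best polynomial-time approximation ratio known to us is $O(\sqrt{k/\log k})$, which is optimal for algorithms that see the polytope only through an oracle. In this paper, we give a deterministic polynomial-time algorithm with ratio $O((k\log n)^{1/4})$. It inscribes an ellipsoid of maximum trace. A large trace forces a large Frobenius norm, and rounding then yields a long chord. A small trace makes the dual solution a good start for the difference of convex functions algorithm. We also show that the exponent $1/4$ of $k$ is optimal: under the randomized exponential time hypothesis, no polynomial-time algorithm has ratio $k^{1/4}/\log k$, even when $\log n\le\log^2k$. As an extension, we approximate arbitrary indefinite quadratic programs with ratio $O(d^{3/4}\log^{1/4}n)$.
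\end{abstract}

\section{Introduction.}
Maximizing a convex quadratic function under linear constraints is a basic problem of global optimization. It arises in computational convexity, in robust optimization, and in testing whether a matrix factorization is identifiable \cite{BGKKLS,SBBH,GL}. It is NP-hard \cite{FO}, even over parallelotopes \cite{BGKL}, and the main question is how well it can be approximated in polynomial time.

In this paper, we determine the exponent of the best approximation ratio as a function of the rank of the objective. Our method shares a norm linearization step with the PhaseLiftOff model of Yin and Xin \cite{YX}. We call our method TraceProbe, since it probes the polytope along directions supplied by a trace maximization.

Let
$$
P=\{y\in\R^d:\ a_j^Ty\le b_j,\ j=1,\dots,n\}
$$
be nonempty and bounded, and let $B\in\R^{k\times d}$ and $f\in\R^k$. All data are rational. We consider the norm maximization problem
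\begin{equation}\label{normmax}
\max_{y\in P}\ \|By-f\|_2
\end{equation}
and the diameter of the image $BP\subset\R^k$,
\begin{equation}\label{diam}
\Delta:=\max_{y,y'\in P}\ \|B(y-y')\|_2 .
\end{equation}
An algorithm has \emph{ratio} $\alpha$ if it finds a feasible solution whose value is at least $1/\alpha$ times the maximum. The choice $B=I_d$ gives the classical problems for $P$ itself. General $B$ covers convex quadratic forms of rank $k$, and bodies in $\R^k$ described by a linear program with auxiliary variables.

Brieden, Gritzmann, Kannan, Klee, Lov\'asz and Simonovits \cite{BGKKLS} obtained the ratio $O(\sqrt{k/\log k})$ for any convex body in $\R^k$ given by an oracle. They also proved that no oracle algorithm does better, randomized or not. If $P$ is centrally symmetric, the semidefinite relaxation of Nemirovski, Roos and Terlaky \cite{NRT} has ratio $O(\sqrt{\log n})$, but this guarantee does not extend to general $P$. On the negative side, Brieden \cite{Br} ruled out constant ratios unless $\mathrm{P}=\mathrm{NP}$. Bellare and Rogaway \cite{BR} ruled out ratios $2^{\log^{\delta}d}$ for quadratic programming, for some $\delta>0$, unless NP has quasi-polynomial algorithms. To our knowledge, it has remained open whether the explicit inequalities allow one to beat the oracle exponent $1/2$, and if so, what the true exponent is.

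The idea of \cite{YX} is to exploit the gap between the trace and the Frobenius norm. For $X\succeq0$, the difference $\Tr(X)-\|X\|_F$ vanishes exactly when $X$ has rank at most one. It is the matrix form of the sparsity measure $\|x\|_1-\|x\|_2$ of \cite{ELX}. To minimize it, one first solves the convex trace problem. One then linearizes the Frobenius norm, using the difference of convex functions algorithm (DCA) \cite{TA}. When the constraints fix the trace, this is a method for maximizing a Euclidean norm over a convex set. We use this linearization step, and the trace and the Frobenius norm also appear in our analysis of an ellipsoid inscribed in $P$. Its Frobenius norm is what produces a long chord, while its trace is what we can maximize:
\begin{equation}\label{primal}
\beta:=\max_{c\in\R^d,\ Y\in\R^{d\times k}}\ \Tr(BY)\quad\mbox{s.t.}\quad \|Y^Ta_j\|_2\le b_j-a_j^Tc,\quad j=1,\dots,n.
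\end{equation}
Rounding the solution of (\ref{primal}) gives a chord of length about $\beta/\sqrt{k\log n}$. One DCA step from the dual solution gives a chord of length about $\Delta^2/\beta$. The product of the two lengths does not depend on $\beta$, and we obtain the ratio $O((k\log n)^{1/4})$. For a polytope in $\R^d$ with polynomially many facets, the ratio for the diameter thus drops from $O(\sqrt{d/\log d})$ to $O((d\log d)^{1/4})$. For the matching lower bound in $k$, we use $\|x\|_1-\|x\|_2$ as an exact test of whether a probability vector is a point mass.

Several of our tools are borrowed. The dual of (\ref{primal}) is an affine decision rule bound in the sense of \cite{BGGN}. Selvi, Ben-Tal, Brekelmans and den Hertog \cite{SBBH} applied such bounds to convex maximization and extracted feasible points from them. That is the closest algorithmic work, and we know of no approximation ratio for it. Our rounding follows \cite{NRT}, and we use Maurey's sampling argument \cite{Pi}. Directions taken from the input serve as probes in the search for sparse vectors \cite{SWW,DH} and in work on $2\to q$ norms \cite{HT}. The lower bound combines the Sherali--Adams relaxation \cite{SA} with large random sets of clauses, as in \cite{AIM} and especially in the work of Dinur and Manurangsi \cite{DM}.
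\medskip

Section 2 fixes notation and derives the dual of (\ref{primal}). Section 3 proves the two chord estimates and the hardness theorem. Section 4 turns the estimates into a deterministic algorithm and extends it to indefinite objectives, where the classical guarantee is $O(d^2)$ \cite{Va,Ye}. Section 5 works out examples which show that both estimates are needed. Section 6 lists what remains open.

\section{Notations and Preliminaries.}
We write $\|\cdot\|$ for the Euclidean norm and $\log$ for the natural logarithm. The slack of the $j$-th constraint is $s_j(y):=b_j-a_j^Ty$. The width of $BP$ in a direction $z\ne0$ is
$$
\omega(z):=\max_{y,y'\in P}\frac{\la z,B(y-y')\ra}{\|z\|}.
$$
It is found by two linear programs, and their solutions satisfy $\|B(y-y')\|\ge\omega(z)$.

The affine hull of $P$ is computable in polynomial time \cite{GLS}. In the upper bounds we therefore assume that $P$ has an interior point, that all $a_j\ne0$, and that $B\ne0$. A rational $LDL^T$ factorization of $B^TB$, with approximate square roots, replaces $B$ by a matrix of full row rank while changing $\|By\|$ by a factor at most $2$. So we also assume $k\le d<n$.

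\begin{lem}\label{basic}
The following statements hold.
\begin{itemize}
\item[\textbf{1.}] $\Tr(X)\le\sqrt k\,\|X\|_F$ for all $X\in\R^{k\times k}$.
\item[\textbf{2.}] $\|x\|^2\le\|x\|_1\|x\|_\infty$. Moreover, $\|x\|_1-\|x\|\ge0$, with equality exactly when $x$ has at most one nonzero entry.
\item[\textbf{3.}] If $p,p'\in P$ have ratio $\alpha$ for (\ref{diam}), then one of them has ratio $1+2\alpha$ for (\ref{normmax}).
\end{itemize}
\end{lem}
\begin{proof}
\textbf{(1)} This is the Cauchy--Schwarz inequality for $\la I_k,X\ra$.

\textbf{(2)} We have $x_i^2\le|x_i|\,\|x\|_\infty$ and $\|x\|_1^2-\|x\|^2=\sum_{i\ne j}|x_ix_j|$.

\textbf{(3)} Let $\nu=\max\{\|Bp-f\|,\|Bp'-f\|\}$. Then $\Delta\le2\alpha\nu$, and every $y\in P$ satisfies $\|By-f\|\le\nu+\Delta$.
\end{proof}

{\bf Duality.} The constraints of (\ref{primal}) say that $c+Yu\in P$ whenever $\|u\|\le1$. The feasible set is thus compact. It has a strictly feasible point, namely an interior point $c$ of $P$ with $Y=0$. Taking $Y$ to be a small multiple of $B^T$ shows that $\beta>0$. With multipliers $\lambda_j\in\R$ and $z_j\in\R^k$ satisfying $\|z_j\|\le\lambda_j$, the Lagrangian is
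$$
\Tr(BY)+\sum_j\big(\lambda_js_j(c)-z_j^TY^Ta_j\big).
$$
By Slater's theorem, the dual problem attains the same value:
\begin{equation}\label{dual}
\beta=\min_{\lambda,z}\ \sum_j\lambda_jb_j\quad\mbox{s.t.}\quad\sum_j\lambda_ja_j=0,\quad\sum_jz_ja_j^T=B,\quad\|z_j\|\le\lambda_j .
\end{equation}
For an optimal $(\lambda,z)$ and all $y,y'\in P$, the two equations in (\ref{dual}) give
\begin{equation}\label{ident}
\sum_j\lambda_js_j(y)=\beta,\qquad B(y-y')=\sum_j\big(s_j(y')-s_j(y)\big)z_j .
\end{equation}

\section{Approximation and Hardness Theory.}
In this section, we prove the upper and lower bounds that locate the exponent at $1/4$.

\subsection{Two chords.}
Fix optimal solutions $(c,Y)$ of (\ref{primal}) and $(\lambda,z)$ of (\ref{dual}). If $\lambda_j=0$ then $z_j=0$, and we ignore this index. Otherwise put $\hat z_j=z_j/\lambda_j$. For an integer $t\ge1$, let $\mathcal Z_t$ be the set of nonzero sums $\pm\hat z_{j_1}\pm\dots\pm\hat z_{j_t}$, with repetitions allowed. Define
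$$
\omega_t:=\max_{z\in\mathcal Z_t}\omega(z),\qquad L:=\sqrt{2\log(4nk)} .
$$
The case $t=1$ already gives the polynomial-time result.

\begin{thm}\label{chords}
For every $t\ge1$, the following hold.
\begin{itemize}
\item[\textbf{1.}] $\omega_t\ge\Delta^2/\sqrt{\Delta^2+4\beta^2/t}$.
\item[\textbf{2.}] There is $\eps\in\{\pm1\}^k$ such that both points $c\pm Y\eps/L$ lie in $P$, and their images under $B$ are at distance
$$
\rho:=\frac{2\|BY\eps\|}{L}\ge\frac{\sqrt2\,\beta}{L\sqrt k}.
$$
\item[\textbf{3.}] $\max\{\omega_t,\rho\}\ge\Delta/\alpha_t$, where
$$
\alpha_t:=\max\Big\{\sqrt2,\ \Big(\frac{8k\log(4nk)}{t}\Big)^{1/4}\Big\}.
$$
\end{itemize}
\end{thm}
\begin{proof}
\textbf{(1)} Let $y,y'$ attain (\ref{diam}) and put $v=B(y-y')$. Define a random vector $Z$ by
$$
Z=\begin{cases}
+2\beta\hat z_j&\mbox{with probability }\lambda_js_j(y')/(2\beta),\\
-2\beta\hat z_j&\mbox{with probability }\lambda_js_j(y)/(2\beta).
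\end{cases}
$$
The slacks are nonnegative. By (\ref{ident}), the probabilities sum to one and $\E Z=v$. Also $\|Z\|\le2\beta$. The mean $\bar Z$ of $t$ independent copies of $Z$ therefore satisfies
$$
\E\bar Z=v,\qquad \E\|\bar Z\|^2\le\Delta^2+4\beta^2/t .
$$
Each value of $\bar Z$ is zero or a positive multiple of an element of $\mathcal Z_t$, so $\la\bar Z,v\ra\le\omega_t\|\bar Z\|$ always. Taking expectations,
$$
\Delta^2=\E\la\bar Z,v\ra\le\omega_t\,\E\|\bar Z\|\le\omega_t\sqrt{\Delta^2+4\beta^2/t}.
$$

\textbf{(2)} Let $X=BY$, which is nonzero since $\Tr(X)=\beta$. Put $u_j=Y^Ta_j/s_j(c)$. If $s_j(c)=0$ then $Y^Ta_j=0$, and we put $u_j=0$. In all cases $\|u_j\|\le1$. Consider
\begin{equation}\label{pot}
F(\eps):=\frac{\|X\eps\|^2}{\|X\|_F^2}-\frac{e^{-L^2/2}}{2n}\sum_{j=1}^n\cosh(L\,u_j^T\eps).
\end{equation}
For uniformly random signs, $\E\|X\eps\|^2=\|X\|_F^2$ and
$$
\E\cosh(L\,u_j^T\eps)=\prod_{i=1}^k\cosh(Lu_{ji})\le e^{L^2/2}.
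$$
Hence $\E F\ge1/2$, and we choose $\eps$ with $F(\eps)\ge1/2$.

The first term of (\ref{pot}) is at most $k$. Since $F(\eps)>0$, we obtain for every $j$
$$
e^{L|u_j^T\eps|}\le2\cosh(L\,u_j^T\eps)\le4nk\,e^{L^2/2}=e^{L^2}.
$$
Thus $|a_j^TY\eps|\le Ls_j(c)$, which means that $c\pm Y\eps/L\in P$. The first term of (\ref{pot}) is also at least $1/2$. By Lemma \ref{basic} (1),
$$
\rho\ge\frac{\sqrt2\,\|X\|_F}{L}\ge\frac{\sqrt2\,\Tr(X)}{L\sqrt k}.
$$

\textbf{(3)} If $4\beta^2/t\le\Delta^2$, then (1) gives $\omega_t\ge\Delta/\sqrt2$. Otherwise it gives $\omega_t\ge\Delta^2\sqrt t/(2\sqrt2\,\beta)$. Multiplying by (2) cancels $\beta$:
$$
\max\{\omega_t,\rho\}^2\ge\omega_t\,\rho\ge\frac{\Delta^2\sqrt t}{2L\sqrt k}.
$$
This is the claim, because $4L^2=8\log(4nk)$.
\end{proof}

The oracle lower bound of \cite{BGKKLS} does not apply here, since the directions $z_j$ are computed from the inequalities themselves.

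\subsection{Hardness under Gaussian projections.}
The randomized exponential time hypothesis (rETH) states that, for some $\eta>0$, no bounded-error randomized algorithm decides 3-SAT on $N$ variables in time $O(2^{\eta N})$.

\begin{thm}\label{hard}
Assume rETH. No randomized polynomial-time algorithm approximates the value of (\ref{normmax}) or of (\ref{diam}) within ratio $k^{1/4}/\log k$ for all large $k$. This holds even if $f=0$ and $\log n\le\log^2k$.
\end{thm}

On such instances $\alpha_1=O(k^{1/4}\sqrt{\log k})$, so the two theorems match up to a factor $O(\log^{3/2}k)$. The proof uses two known results.

\begin{lem}[\cite{Di,IPZ}]\label{pcp}
There are constants $\delta\in(0,1)$ and $c_0\ge1$ with the following property. Under rETH, no bounded-error algorithm running in time $2^{O(m/\log^{c_0+1}m)}$ distinguishes satisfiable 3-CNF formulas with $m$ clauses from those in which every assignment violates at least $\delta m$ clauses.
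\end{lem}

Indeed, the sparsification lemma \cite{IPZ} shows that rETH excludes time $2^{o(N)}$ for formulas with $N$ clauses. Dinur's PCP theorem \cite{Di} reduces such formulas in polynomial time to the above gap problem, with $m=O(N\log^{c_0}N)$.

\begin{lem}[Chevet's inequality, see {\cite[Section 8.7]{Ve}}]\label{chevet}
Let $T\subset\R^N$ be compact. Let $G\in\R^{k\times N}$ and $g\in\R^N$ have independent standard Gaussian entries. Then
$$
\E\max_{x\in T}\|Gx\|\le\sqrt k\,\max_{x\in T}\|x\|+\E\max_{x\in T}\la g,x\ra .
$$
\end{lem}

We now describe the reduction. Take a formula as in Lemma \ref{pcp}, with $m$ large, and set
$$
w=\Big\lceil\frac{m}{\log^{c_0+2}m}\Big\rceil,\qquad h=\Big\lceil\frac{6m}{\delta w}\Big\rceil,\qquad D=2^{\lceil\sqrt m\rceil},\qquad k=D^2m .
$$
Note that $h=O(\log^{c_0+2}m)$ and $h\log D=o(w)$.

For a set $S$ of clauses, let $V(S)$ be the set of their variables. Let $\Sat(S)$ be the set of assignments to $V(S)$ that satisfy all of $S$. In particular, $\Sat(\emptyset)$ has one element. The polytope $P$ consists of the families $\mu=(\mu_S)_{|S|\le2w}$ such that
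\begin{itemize}
\item[$\bullet$] $\mu_S$ is a nonnegative measure on $\Sat(S)$,
\item[$\bullet$] $\mu_S$ is the marginal of $\mu_{S'}$ whenever $S\subset S'$,
\item[$\bullet$] the common total mass of these measures is at most $1$.
\end{itemize}
It is bounded, contains $0$, and has $2^{O(w\log m)}$ variables and constraints.

Choose sets $W_1,\dots,W_D$ independently, each by drawing $w$ clauses uniformly with replacement. We call them \emph{windows}, and write
$$
x(\mu):=(\mu_{W_1},\dots,\mu_{W_D})
$$
for the concatenated vector. Each block has $\ell_1$ norm at most $1$. By Lemma \ref{basic} (2), a block has Euclidean norm $1$ exactly when it is a point mass. So $\|x(\mu)\|^2\le D$, and equality holds for the point masses induced by a satisfying assignment. The next lemma shows how far the norm falls in the other case.

\begin{lem}\label{sound}
Suppose that every assignment violates at least $\delta m$ clauses. With probability at least $1-e^{-m}$ over the windows, $\|x(\mu)\|^2\le h$ for all $\mu\in P$.
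\end{lem}
\begin{proof}
A fixed set of more than $\delta m/2$ clauses is missed by $h$ given windows with probability at most $e^{-\delta hw/2}\le e^{-3m}$. There are at most $2^mD^h\le4^m$ choices of the set and of the windows. Hence, with probability at least $1-e^{-m}$, any $h$ windows with distinct indices cover all but at most $\delta m/2$ clauses. Assume that this is the case.

Fix a nonzero $\mu\in P$, so that every $\Sat(W_i)$ is nonempty. Let $\tau_i\in\Sat(W_i)$ be an assignment of largest mass under $\mu_{W_i}$. By Lemma \ref{basic} (2), it suffices to prove
\begin{equation}\label{summax}
\sum_{i=1}^D\mu_{W_i}(\tau_i)\le h .
\end{equation}

Let $I\subset\{1,\dots,D\}$ have $h$ elements. Define a global assignment $\sigma_I$ as follows. A variable $\xi$ receives the value $\tau_i(\xi)$, where $i\in I$ is the least index with $\xi\in V(W_i)$. It receives the value $0$ if there is no such index. Let $\mathcal B_I$ be the set of clauses in $\bigcup_{i\in I}W_i$ that $\sigma_I$ violates. By the covering property, $|\mathcal B_I|\ge\delta m/2$.

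A clause of $\mathcal B_I$ lies in some $W_i$ with $i\in I$, and is satisfied by $\tau_i$ but not by $\sigma_I$. It therefore contains a variable on which two of the assignments $\tau_i$, $i\in I$, are defined and disagree.

A set of $w$ random clauses misses a given $\mathcal B_I$ with probability at most $e^{-\delta w/2}$. Since $D^he^{-\delta w/2}<1$, some set $S$ with $|S|\le w$ meets every $\mathcal B_I$. Let $E_i\subset\Sat(S)$ consist of the assignments that agree with $\tau_i$ on $V(S)\cap V(W_i)$. For every $I$, the set $V(S)$ contains a variable of disagreement. Hence no assignment belongs to $h$ of the sets $E_i$, and
$$
\sum_{i=1}^D\mu_S(E_i)\le h-1 .
$$
Finally, $|S\cup W_i|\le2w$, so $\mu_S$ and $\mu_{W_i}$ are marginals of the single measure $\mu_{S\cup W_i}$. An assignment that restricts to $\tau_i$ on $V(W_i)$ restricts to an element of $E_i$ on $V(S)$. Thus $\mu_{W_i}(\tau_i)\le\mu_S(E_i)$, and (\ref{summax}) follows.
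\end{proof}

\begin{proof}[Proof of Theorem \ref{hard}]
Let $G$ be a standard Gaussian matrix with $k$ rows, independent of the windows. Let $\tilde G$ be obtained by rounding its entries to the nearest multiples of $1/D$, and define $B\mu:=\tilde Gx(\mu)$. Since $\|x(\mu)\|_1\le D$, we have
\begin{equation}\label{round}
\|B\mu-Gx(\mu)\|\le\sqrt k\quad\mbox{for all }\mu\in P.
\end{equation}
Write $R=\max_{\mu\in P}\|B\mu\|$. As $0\in P$, we have $R\le\Delta\le2R$.

Suppose that the formula is satisfiable, and fix $\mu\in P$ with $\|x(\mu)\|^2=D$. Then $\|Gx(\mu)\|^2/D$ is chi-square with $k$ degrees of freedom. By (\ref{round}), with probability $1-o(1)$,
$$
R\ge\tfrac13\sqrt{kD}.
$$

Suppose instead that every assignment violates at least $\delta m$ clauses, and condition on the conclusion of Lemma \ref{sound}. Each block of $x(\mu)$ is nonnegative, has $\ell_1$ norm at most $1$, and has at most $8^w$ entries. Therefore
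$$
\E\max_{\mu\in P}\la g,x(\mu)\ra\le D\sqrt{2\log(8^w+1)}\le D\sqrt m=\sqrt k .
$$
Lemma \ref{chevet} gives $\E\max_\mu\|Gx(\mu)\|\le2\sqrt{kh}$. By Markov's inequality and (\ref{round}), with probability at least $0.95$,
$$
R\le41\sqrt{kh}.
$$

In the two cases, the values of $R$, and likewise those of $\Delta$, are separated by a factor of at least $\sqrt{D/h}/246$. Since $\log k\ge\sqrt m$, we have
$$
\frac{k^{1/4}}{\log k}\le\frac{\sqrt D}{m^{1/4}}=o\Big(\sqrt{D/h}\Big).
$$
An algorithm with ratio $k^{1/4}/\log k$ thus distinguishes the two cases. The instance is built in time $2^{O(w\log m)}=2^{O(m/\log^{c_0+1}m)}$, so polynomial running time contradicts Lemma \ref{pcp}. Finally, $\log n=O(w\log m)\le m\le\log^2k$.
\end{proof}

\begin{rmk}
In these instances $d$ is much larger than $k$. Theorem \ref{hard} is therefore sharp in the rank of the objective, that is, in the dimension of the space containing $BP$. It does not give the lower bound $d^{1/4-o(1)}$ for $B=I_d$.
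\end{rmk}

\section{Algorithms.}
In this section, we make Theorem \ref{chords} constructive and then treat general quadratic objectives.

\subsection{Difference of convex functions algorithm.}
Problem (\ref{diam}) minimizes the indicator function of $P\times P$ minus the convex function $\|B(y-y')\|$. The DCA linearizes the second term. For a direction $z\ne0$, its step is
\begin{equation}\label{dca}
p\in\arg\max_{y\in P}\la z,By\ra,\qquad p'\in\arg\min_{y\in P}\la z,By\ra ,
\end{equation}
where we take vertex solutions. The result satisfies $\|B(p-p')\|\ge\omega(z)$. If $z=B(y-y')$ comes from a feasible pair, then $\omega(z)\ge\|z\|$, so a step never shortens the chord. As in \cite{YX}, the starting directions come from the trace problem. Here they are read from its dual.

\begin{algorithm}
\caption{TraceProbe with parameter $t\ge1$}\label{alg}
\begin{algorithmic}[1]
\STATE Solve (\ref{primal}) and (\ref{dual}).
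\STATE Choose $\eps\in\{\pm1\}^k$ one sign at a time, maximizing the conditional expectation of (\ref{pot}).
\STATE Perform the step (\ref{dca}) for $z=BY\eps$ and for every $z\in\mathcal Z_t$.
\STATE Return the pair with the largest value of $\|B(p-p')\|$.
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{main}
Algorithm \ref{alg} is deterministic, and its running time is $(2n)^t$ times a polynomial in $t$ and the input length. It returns two vertices of $P$ with ratio $O(\alpha_t)$ for (\ref{diam}). One of them has ratio $O(\alpha_t)$ for (\ref{normmax}). In particular, both problems have polynomial-time ratio $O((k\log n)^{1/4})$.
\end{thm}
\begin{proof}
Assume first that all computations are exact. The conditional expectation of $F$ never decreases in line 2, so $F(\eps)\ge1/2$. The direction $BY\eps$ then comes from the feasible pair $c\pm Y\eps/L$, and (\ref{dca}) returns a chord of length at least $\rho$. The at most $(2n)^t$ other directions include one that returns a chord of length at least $\omega_t$. Theorem \ref{chords} (3) and Lemma \ref{basic} (3) give the ratios. The next subsection shows that rational arithmetic costs only a constant factor.
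\end{proof}

\begin{rmk}
For every $n$, the ratio $O(k^{1/3})$ is attainable in polynomial time. Following \cite{BGKKLS}, split $\R^k$ into coordinate blocks of size at most $\ell=\min\{k,\lceil\log n\rceil\}$. In each block, probe all $2^{O(\ell)}$ nonzero integer vectors of norm at most $2\sqrt\ell$. Every direction in the block is within angle $\pi/6$ of a probe, so this has ratio $O(\sqrt{k/\ell})$. The better of this bound and $\alpha_1$ is $O(k^{1/3})$.
\end{rmk}

\begin{rmk}
With $t=O(\log^5n)$, Theorem \ref{main} attains the ratio $k^{1/4}/\log k$ for large $k$ in quasi-polynomial time. That ratio therefore cannot be NP-hard unless NP has quasi-polynomial algorithms. This explains the use of rETH in Theorem \ref{hard}.
\end{rmk}

\subsection{Solving the subproblems.}
Both (\ref{primal}) and (\ref{dual}) are second-order cone programs. The first has a bounded feasible set and a strictly feasible point, as noted in Section 2. For the second, boundedness of $P$ provides a solution $z$ of $\sum_jz_ja_j^T=B$ and a positive vector $\lambda$ with $\sum_j\lambda_ja_j=0$. Scaling $\lambda$ up makes the pair strictly feasible. The dual level sets are bounded, because $\sum_j\lambda_jb_j=\sum_j\lambda_js_j(c)$ for an interior point $c$ of $P$.

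These points and bounds have polynomial bit length, and so does a positive lower bound for $\beta$. The ellipsoid method \cite{GLS} therefore finds, in polynomial time, rational feasible solutions of (\ref{primal}) and (\ref{dual}) with values $\beta_-\ge\beta/2$ and $\beta_+\le2\beta$. Part (1) of Theorem \ref{chords} uses only dual feasibility and holds with $\beta_+$. Part (2) uses only primal feasibility and holds with $\beta_-$. It also holds with a rational number in $[L,2L]$ in place of $L$.

For line 2, let $X_1,\dots,X_k$ be the columns of $X=BY$. Given the first $i$ signs, the conditional expectations of $\|X\eps\|^2$ and of $\cosh(L\,u_j^T\eps)$ are
$$
\Big\|\sum_{l\le i}\eps_lX_l\Big\|^2+\sum_{l>i}\|X_l\|^2
\qquad\mbox{and}\qquad
\cosh\Big(L\sum_{l\le i}u_{jl}\eps_l\Big)\prod_{l>i}\cosh(Lu_{jl}).
$$
Evaluating the conditional expectation of $F$ to within $1/(8k)$ loses at most $1/(4k)$ per sign, so $F(\eps)\ge1/4$. The two points are then still feasible, and the bound on $\rho$ loses a factor $\sqrt2$. All the remaining subproblems are linear programs.

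\subsection{Indefinite objectives.}
Let $\varphi(y)=y^TQy+g^Ty$ with an arbitrary symmetric $Q$. Let $\varphi_{\max}$ and $\varphi_{\min}$ be its extreme values on $P$. As usual \cite{BR,Va}, a point $\hat y\in P$ has \emph{relative ratio} $\gamma$ if
$$
\varphi(\hat y)-\varphi_{\min}\ge(\varphi_{\max}-\varphi_{\min})/\gamma .
$$
Inscribed ellipsoids give a ratio quadratic in the dimension \cite{Va,Ye}. The argument below gives a nearly linear ratio when it is fed the oracle algorithm of \cite{BGKKLS}. With TraceProbe, the exponent drops below one.

\begin{thm}\label{indef}
A point with relative ratio $O(d^{3/4}\log^{1/4}n)$ can be found in deterministic polynomial time.
\end{thm}

We first approximate $P-P$ by a polytope with few vertices, using a rank-one update of Khachiyan's type \cite{Kh}.

\begin{lem}\label{vpoly}
In polynomial time one can find vertices $p_i,p_i'$ of $P$ such that, with $x_i=p_i-p_i'$,
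$$
P-P\subset\gamma\cdot\conv\{\pm x_i\},\qquad\gamma=O(d^{3/4}\log^{1/4}n).
$$
\end{lem}
\begin{proof}
We maintain a matrix $\Sigma=\sum_i\pi_ix_ix_i^T\succ0$, where $\pi$ is a probability vector. Initially we take $d$ linearly independent differences of vertices, found by linear programming, with equal weights. The ellipsoid $\mathcal E=\{x:x^T\Sigma^{-1}x\le1\}$ lies in $\conv\{\pm x_i\}$, because its support function satisfies
$$
\sqrt{u^T\Sigma u}\le\max_i|\la x_i,u\ra| .
$$
Apply Theorem \ref{main} with $t=1$ to a rational $B$ for which $\|Bx\|$ is within a factor $2$ of $\sqrt{x^T\Sigma^{-1}x}$. It returns a difference $x$ of two vertices that maximizes $\sqrt{x^T\Sigma^{-1}x}$ over $P-P$ up to a factor $\alpha=O((d\log n)^{1/4})$.

If $x^T\Sigma^{-1}x\le4d$, then $P-P\subset2\alpha\sqrt d\,\mathcal E$, and we stop. Otherwise we add $x$ to the list and replace $\Sigma$ by $(1-\theta)\Sigma+\theta xx^T$, where $\theta=1/(2d)$. The determinant is multiplied by
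$$
(1-\theta)^{d-1}\big(1-\theta+\theta\,x^T\Sigma^{-1}x\big)\ge3(1-\theta)^d\ge3/2 .
$$
The vertices of $P$ have polynomial bit length, so $|\log\det\Sigma|$ is polynomially bounded at the start, and $\log\det\Sigma$ stays polynomially bounded above. The number of rounds, and hence the bit length of $\Sigma$, is polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indef}]
Let $\Gamma=\varphi_{\max}-\varphi_{\min}$ and $\kappa=\max\{|x^TQx'|:x,x'\in P-P\}$. It suffices to produce a list of points of $P$ on which $\varphi$ varies by at least $\Gamma/(32\gamma)$, and to return the best of them.

For each $x_i$ of Lemma \ref{vpoly}, find $q_i,q_i'\in P$ maximizing $x_i^TQ(q_i-q_i')$ by linear programming. By that lemma, one of these maxima is at least $\kappa/\gamma$. Dropping the index, we have
$$
\varphi\Big(\frac{p+q}2\Big)-\varphi\Big(\frac{p+q'}2\Big)-\varphi\Big(\frac{p'+q}2\Big)+\varphi\Big(\frac{p'+q'}2\Big)=\frac12(p-p')^TQ(q-q').
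$$
Thus $\varphi$ varies by at least $\kappa/(4\gamma)$ on these four midpoints, which we put on the list.

Next fix $y_0\in P$. On $P$, the function $\varphi$ differs from its linearization at $y_0$ by at most $\kappa$. The linearization therefore has range at least $\Gamma-2\kappa$. At its maximizer and minimizer, which we also put on the list, the values of $\varphi$ differ by at least $\Gamma-4\kappa$.

If $\kappa\le\Gamma/8$, these two points give a variation of at least $\Gamma/2$. Otherwise the four midpoints give at least $\Gamma/(32\gamma)$.
\end{proof}

\section{Examples.}
In this section, we evaluate the quantities of Theorem \ref{chords} exactly on one family. Let $B=I_d$, and let $P$ be the product of $N$ regular simplices, each of dimension $r$, inradius $1$ and center $0$. Then $d=Nr$, the $a_j$ are unit vectors, and $b_j=1$. We have $\sum_ja_j=0$ and $\sum_ja_ja_j^T=\frac{r+1}rI_d$. Hence
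$$
(c,Y)=(0,I_d)\qquad\mbox{and}\qquad\lambda_j=\frac r{r+1},\quad z_j=\lambda_ja_j
$$
are feasible for (\ref{primal}) and (\ref{dual}) with the common value $\beta=d$, and are optimal. Each simplex has height $r+1$ and edge length $\sqrt{2r(r+1)}$. It follows that
$$
\Delta=\sqrt{2d(r+1)},\qquad\omega_1=r+1,\qquad\rho=2\sqrt d/L .
$$

\begin{table}[htbp]
\centering
\begin{tabular}{lccc}
\toprule
polytope & $\Delta$ & $\omega_1$ & $\rho$\\
\midrule
cube, $r=1$ & $d^{1/2}$ & $1$ & $d^{1/2}/L$\\
simplex, $r=d$ & $d$ & $d$ & $d^{1/2}/L$\\
balanced product, $r=\sqrt d$ & $d^{3/4}$ & $d^{1/2}$ & $d^{1/2}/L$\\
\bottomrule
\end{tabular}
\caption{The diameter and the two chord estimates, up to constant factors.}\label{tab}
\end{table}

Table \ref{tab} shows that the cube needs the rounding estimate and the simplex needs the DCA estimate. For the balanced product, both estimates fall short by a factor of order at least $d^{1/4}$. Theorem \ref{chords} (3) with $t=1$ is therefore sharp up to the logarithm, even when $k=d$. The reduction in Theorem \ref{hard} has the same proportions. It uses $D$ windows in dimension $k=D^2m$, where $m$ is only polylogarithmic in $D$.

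\section{Conclusions.}
We showed that a trace maximization, followed by rounding and by one DCA step, approximates norm maximization over a polytope with ratio $O((k\log n)^{1/4})$. This passes the square-root barrier of the oracle model. Under rETH the exponent $1/4$ of $k$ is optimal, which settles the exponent whenever $\log n=k^{o(1)}$. The same algorithm gives the relative ratio $O(d^{3/4}\log^{1/4}n)$ for all quadratic programs over polytopes. We have not proved that $1/4$ is optimal when $k=d$, or that $3/4$ is optimal for indefinite objectives. It is also open whether the factor $\log^{1/4}n$ can be removed in polynomial time.

\begin{thebibliography}{99}
\bibitem{AIM} S. Aaronson, R. Impagliazzo and D. Moshkovitz, AM with multiple Merlins, Proc. CCC, 2014.
\bibitem{BR} M. Bellare and P. Rogaway, The complexity of approximating a nonlinear program, Math. Program. 69 (1995).
\bibitem{BGGN} A. Ben-Tal, A. Goryashko, E. Guslitzer and A. Nemirovski, Adjustable robust solutions of uncertain linear programs, Math. Program. 99 (2004).
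\bibitem{BGKL} H. L. Bodlaender, P. Gritzmann, V. Klee and J. van Leeuwen, Computational complexity of norm-maximization, Combinatorica 10 (1990).
\bibitem{Br} A. Brieden, Geometric optimization problems likely not contained in APX, Discrete Comput. Geom. 28 (2002).
\bibitem{BGKKLS} A. Brieden, P. Gritzmann, R. Kannan, V. Klee, L. Lov\'asz and M. Simonovits, Deterministic and randomized polynomial-time approximation of radii, Mathematika 48 (2001).
\bibitem{DH} L. Demanet and P. Hand, Scaling law for recovering the sparsest element in a subspace, Inf. Inference 3 (2014).
\bibitem{Di} I. Dinur, The PCP theorem by gap amplification, J. ACM 54 (2007).
\bibitem{DM} I. Dinur and P. Manurangsi, ETH-hardness of approximating 2-CSPs and directed Steiner network, Proc. ITCS, 2018.
\bibitem{ELX} E. Esser, Y. Lou and J. Xin, A method for finding structured sparse solutions to nonnegative least squares problems with applications, SIAM J. Imaging Sci. 6 (2013).
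\bibitem{FO} R. M. Freund and J. B. Orlin, On the complexity of four polyhedral set containment problems, Math. Program. 33 (1985).
\bibitem{GL} N. Gillis and R. Luce, Checking the sufficiently scattered condition using a global non-convex optimization software, arXiv:2402.06019.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver, Geometric Algorithms and Combinatorial Optimization, Springer, 1988.
\bibitem{HT} S. B. Hopkins and S. Tiegel, Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications, preprint, 2026.
\bibitem{IPZ} R. Impagliazzo, R. Paturi and F. Zane, Which problems have strongly exponential complexity?, J. Comput. System Sci. 63 (2001).
\bibitem{Kh} L. G. Khachiyan, Rounding of polytopes in the real number model of computation, Math. Oper. Res. 21 (1996).
\bibitem{NRT} A. Nemirovski, C. Roos and T. Terlaky, On maximization of quadratic form over intersection of ellipsoids with common center, Math. Program. 86 (1999).
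\bibitem{TA} Pham Dinh Tao and Le Thi Hoai An, Convex analysis approach to d.c. programming: theory, algorithms and applications, Acta Math. Vietnam. 22 (1997).
\bibitem{Pi} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey, S\'eminaire d'Analyse Fonctionnelle, \'Ecole Polytechnique, 1980--1981.
\bibitem{SBBH} A. Selvi, A. Ben-Tal, R. Brekelmans and D. den Hertog, Convex maximization via adjustable robust optimization, INFORMS J. Comput. 34 (2022).
\bibitem{SA} H. D. Sherali and W. P. Adams, A hierarchy of relaxations between the continuous and convex hull representations for zero-one programming problems, SIAM J. Discrete Math. 3 (1990).
\bibitem{SWW} D. A. Spielman, H. Wang and J. Wright, Exact recovery of sparsely-used dictionaries, Proc. COLT, 2012.
\bibitem{Va} S. A. Vavasis, Polynomial time weak approximation algorithms for quadratic programming, in Complexity in Numerical Optimization, World Scientific, 1993.
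\bibitem{Ve} R. Vershynin, High-Dimensional Probability, Cambridge University Press, 2018.
\bibitem{Ye} Y. Ye, On affine scaling algorithms for nonconvex quadratic programming, Math. Program. 56 (1992).
\bibitem{YX} P. Yin and J. Xin, PhaseLiftOff: an accurate and stable phase retrieval method based on difference of trace and Frobenius norms, Commun. Math. Sci. 13 (2015).
\end{thebibliography}

\end{document}
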